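\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\newtheorem{icorollary}[itheorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Fractal uncertainty for mean porous sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine at which scales two sets must have holes in order to force a fractal uncertainty principle.
The theorems of Bourgain--Dyatlov and Cohen require holes at every location and every scale.
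We prove, in all dimensions, that it is enough for each pair of points, one from each set, to see holes at a positive proportion of dual scales.
These scales may depend arbitrarily on the points, and no weaker condition on them suffices.
In particular, mean porosity with frequencies $p$ and $q$ forces a fractal uncertainty principle if and only if $p+q>1$.
\end{abstract}

\maketitle

\section{Introduction}

A fractal uncertainty principle says that a function and its Fourier transform cannot both be concentrated near fractal sets.
Estimates of this kind were introduced by Dyatlov and Zahl \cite{DZ}, and they have become a basic tool in quantum chaos; see \cite{Dy} for a survey.

Throughout, $n\in\N$ and $h=2^{-n}$.
We write $\widehat f(\xi)=\int_{\R^d} f(x)e^{-2\pi i x\cdot\xi}\,dx$, and $\F_hf(y)=h^{-d/2}\widehat f(y/h)$ is the unitary semiclassical Fourier transform.
The estimate in question, for Borel sets $X,Y\subset\R^d$ which may depend on $h$, is
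\begin{equation}\label{e:fup}
    \|\one_Y\F_h\one_X\|_{L^2\to L^2}\leq Ch^\beta,
\end{equation}
where $\beta>0$ and $C$ are independent of $h$.

The standard hypothesis leading to \eqref{e:fup} is porosity.
Let $0<\nu<1$.
We say that $E\subset\R^d$ is \emph{$\nu$-porous at $(x,r)$} if there is a point $z$ with
\begin{equation*}
    |z-x|\leq r\qquad\text{and}\qquad\dist(z,E)\geq\nu r.
\end{equation*}
If every line through $x$ contains such a point, then $E$ is \emph{$\nu$-line porous at $(x,r)$}.
The two notions agree when $d=1$.
The following theorem is due to Bourgain and Dyatlov for $d=1$ (the formulation with porosity is from \cite{DJ}) and to Cohen for $d\geq2$, after earlier work of Han and Schlag \cite{HS}.

\begin{proposition}[\cite{BD,Co}]\label{p:known}
    Let $X,Y\subset[0,1]^d$.
    Suppose that $X$ is $\nu$-porous and $Y$ is $\nu$-line porous at $(x,r)$ for all $x\in\R^d$ and all $h\leq r\leq1$.
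    Then \eqref{e:fup} holds with $\beta>0$ and $C$ depending only on $d$ and $\nu$.
\end{proposition}

A condition involving lines is needed because of the example of two orthogonal segments in the plane.
Already the case $d=1$ implies that convex co-compact hyperbolic surfaces have an essential spectral gap \cite{BD}, and that semiclassical measures on compact negatively curved surfaces have full support \cite{DJ,DJN}.

However, many fractals arising from random or non-uniformly hyperbolic systems are not porous at all scales.
They are often \emph{mean porous}, a notion introduced by Koskela and Rohde \cite{KR}: each point sees holes at a definite proportion of scales, but these scales vary from point to point.
Examples include Collet--Eckmann Julia sets other than the sphere \cite{PR} and fractal percolation \cite{BJ,CORS}.

Dyatlov, Jin and Nonnenmacher \cite[\S2.4]{DJN} extended the one-dimensional theorem to sets which are porous throughout two fixed intervals of scales, provided that the first interval overlaps the dual of the second.
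Other routes to \eqref{e:fup} rely on Dolgopyat's method \cite{BLT} or on Fourier decay \cite{BKS}.
They improve the exponent given by the volumes of $X$ and $Y$, and so require the dimensions to be small enough.
This leaves a basic question, which to our knowledge has remained open even on the line: does the fractal uncertainty principle hold for mean porous sets, and exactly which patterns of porous scales force it?

\subsection{Porous scales and uncertainty}
Write $[n]=\{1,\ldots,n\}$.
For $x\in X$ and $y\in Y$, we record the porous scales by
\begin{align*}
    P_\nu(X,x)&=\{j\in[n]:X\text{ is $\nu$-porous at }(x,2^{-j})\},\\
    Q_\nu(Y,y)&=\{j\in[n]:Y\text{ is $\nu$-line porous at }(y,2^{j}h)\}.
\end{align*}
Thus a common index corresponds to a pair of \emph{dual} scales, whose product is $h$.
For $P,Q\subset[n]$ and an integer $T\geq0$, put
\begin{equation*}
    N_T(P,Q)=\#\{j\in P:\dist(j,Q)\leq T\},
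\end{equation*}
so that $N_0(P,Q)=\#(P\cap Q)$.
Our main result is as follows.

\begin{itheorem}\label{it:main}
    Let $d\in\N$, let $\nu,\theta\in(0,1)$, and let $T\geq0$ be an integer.
    There are $\beta>0$ and $C$, depending only on these parameters, such that \eqref{e:fup} holds for all $n\in\N$ and all Borel sets $X,Y\subset\R^d$ satisfying
    \begin{equation*}
        N_T\bigl(P_\nu(X,x),Q_\nu(Y,y)\bigr)\geq\theta n\qquad\text{for all }x\in X\text{ and }y\in Y.
    \end{equation*}
\end{itheorem}

This contains Proposition~\ref{p:known}, which is not used in the proof.
One step is a compactness argument, so in contrast to \cite{JZ} we do not obtain an explicit value of $\beta$.

Our second result shows that Theorem~\ref{it:main} covers every condition on the porous scales which forces \eqref{e:fup}.
For each $n$, let $\mathcal P_n$ and $\mathcal Q_n$ be non-empty families of subsets of $[n]$.
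Call a pair of Borel sets $(X,Y)$ \emph{$(\nu,n)$-admissible} if $P_\nu(X,x)$ contains a member of $\mathcal P_n$ for every $x\in X$, and $Q_\nu(Y,y)$ contains a member of $\mathcal Q_n$ for every $y\in Y$.

\begin{itheorem}\label{it:char}
    For every $d\in\N$, the following are equivalent.
    \begin{enumerate}
        \item[(i)] For every $\nu\in(0,1)$, there are $\beta>0$ and $C$ such that \eqref{e:fup} holds for all $n$ and all $(\nu,n)$-admissible pairs.
        \item[(ii)] There are $\beta>0$ and $C$ such that \eqref{e:fup} holds for all $n$ and all $(1/2,n)$-admissible pairs of subsets of $[0,1]^d$.
        \item[(iii)] There is an integer $T\geq0$ such that
        \begin{equation*}
            \liminf_{n\to\infty}\ \min_{P\in\mathcal P_n,\,Q\in\mathcal Q_n}\frac{N_T(P,Q)}{n}>0.
        \end{equation*}
    \end{enumerate}
\end{itheorem}

If only the number of porous scales is prescribed, we obtain a sharp threshold.

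\begin{icorollary}\label{ic:mean}
    Let $p,q\in(0,1]$ and $0<\nu\leq1/2$.
    Consider all Borel sets $X,Y\subset\R^d$ such that
    \begin{equation*}
        \#P_\nu(X,x)\geq pn\quad\text{for all }x\in X,\qquad\#Q_\nu(Y,y)\geq qn\quad\text{for all }y\in Y.
    \end{equation*}
    Then \eqref{e:fup} holds for all such pairs, with $\beta>0$ and $C$ depending only on $d,\nu,p,q$, if and only if $p+q>1$.
\end{icorollary}

In particular, if one set is as in Proposition~\ref{p:known}, then any positive frequency of holes suffices for the other.
As an illustration in which neither set is porous, we show in \S\ref{ss:perc} that \eqref{e:fup} holds for neighbourhoods of any two fractal percolation sets, however close their dimensions are to $d$.

The obstacle in proving Theorem~\ref{it:main} is the dependence of the scales on the points.
The iteration in \cite{BD} gains a fixed factor at each scale simultaneously over all of $X$ and $Y$.
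Sorting the points by their sets of porous scales would restore this uniformity, but it can create $h^{-1}$ pieces, which destroys the gain.
We instead estimate the Fourier transform between exponentially weighted spaces, in the spirit of the escape functions of \cite{HeS}.
The weights reward a point for each scale at which it sees a hole, and heavily penalize the holes themselves.
If the weights have strength $\kappa$, then the interaction between different scales costs only $O(\kappa^2)$ per scale.
For small $\kappa$, everything therefore reduces to an operator inequality at a single scale, and this in turn follows from a qualitative uniqueness theorem.

The uniqueness theorem is proved in \S\ref{s:unique}, Theorem~\ref{it:main} in \S\ref{s:main}, and Theorem~\ref{it:char} and Corollary~\ref{ic:mean} in \S\ref{s:sharp}.

\subsection{Notation}
We write $B(x,r)$ for the open ball and $E(r)=\{x:\dist(x,E)\leq r\}$.
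We let $\rho_{E,r}$ be the convolution of $\one_{E(2r)}$ with a fixed smooth probability density, rescaled to be supported in $B(0,r)$.
Then $0\leq\rho_{E,r}\leq1$, $\rho_{E,r}=1$ on $E(r)$, $\rho_{E,r}=0$ outside $E(3r)$, and $|\partial^\alpha\rho_{E,r}|\leq C_\alpha r^{-|\alpha|}$.
A bounded function $a$ is identified with the corresponding multiplication operator on $L^2(\R^d)$, and $b(D)$ is the operator which multiplies $\widehat f$ by $b$.
Inequalities between self-adjoint operators refer to their quadratic forms.

\section{A uniqueness theorem for sparse holes}\label{s:unique}

This section is devoted to the following statement.

\begin{proposition}\label{p:unique}
    Let $g$ be a tempered distribution on $\R^d$ which vanishes on a non-empty open set.
    Suppose that there are $\nu\in(0,1)$, $\xi_0\in\R^d$, and a set $S\subset\N$ of positive lower density such that $\supp\widehat g$ is $\nu$-line porous at $(\xi_0,2^k)$ for all $k\in S$.
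    Then $g=0$.
\end{proposition}

For $d=1$, this is a consequence of Beurling's gap theorem \cite[Chapter~VII]{Ko}.
In general, we follow the strategy of \cite{BD,Co} and multiply $\widehat g$ by an entire function so as to make $g$ quasianalytic.
Our multiplier is allowed to grow exponentially inside the holes.
This is why one hole per line, at only some of the scales, is enough.

We use two classical results.
\begin{enumerate}
    \item[(H)] \emph{H\"ormander's theorem} \cite[Theorem~4.4.4]{Ho}.
    If $u$ is plurisubharmonic on $\C^d$ and $e^{-u}$ is integrable near $0$, then there is an entire function $F$ with $F(0)=1$ and $\int_{\C^d}|F(\zeta)|^2e^{-u(\zeta)}(1+|\zeta|^2)^{-3d}\,d\zeta<\infty$.
    \item[(DC)] \emph{The Denjoy--Carleman theorem} \cite[Chapter~IV]{Ko}, in the following special case.
    If $G\in C^\infty(\R)$ vanishes on an interval and $\|G^{(m)}\|_\infty\leq(Cm\log m)^m$ for all $m\geq2$, then $G=0$.
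\end{enumerate}

\subsection{Plurisubharmonic extension of weights}
For $w\in C_c^\infty(\R^d\setminus\{0\})$ and $v\in S^{d-1}$, write
\begin{equation*}
    I_w(v)=\int_\R w(sv)s^{-2}\,ds.
\end{equation*}
The next lemma is a variant of Cohen's construction \cite{Co}.
Both the extension operator and the idea of making $I_w$ independent of the direction are his.
We give a direct proof using plane waves.

\begin{lemma}\label{l:psh}
    Let $(w_k)_{k\geq1}$ be smooth real functions which are supported in a common compact subset of $\R^d\setminus\{0\}$ and uniformly bounded in $C^m$ for every $m$.
    Suppose that each $I_{w_k}$ is a constant $c_k$, and that the partial sums of $\sum_kc_k$ are bounded.
    Then
    \begin{equation*}
        \omega(\xi)=\sum_{k\geq1}2^kw_k(2^{-k}\xi)
    \end{equation*}
    is Lipschitz, $\omega(0)=0$, and there is a plurisubharmonic function $u$ on $\C^d$ such that
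    \begin{equation}\label{e:psh}
        |u(\xi+i\eta)-\omega(\xi)|\leq C|\eta|\qquad\text{for all }\xi,\eta\in\R^d.
    \end{equation}
\end{lemma}

\begin{proof}
    The summands vanish at $0$, have uniformly bounded gradients, and have supports with bounded overlap.
    This gives the claims about $\omega$.

    For real $w\in C_c^\infty(\R^d\setminus\{0\})$, $v\in S^{d-1}$, and $s,\tau\in\R$, define the real numbers
    \begin{align*}
        U_w(v,s+i\tau)&=\frac12\int_\R e^{2\pi irs-2\pi|r\tau|}\,\widehat w(rv)|r|^{d-1}\,dr,\\
        m_w(v,s)&=\int_\R e^{2\pi irs}\,\widehat w(rv)|r|^d\,dr.
    \end{align*}
    Fourier inversion in polar coordinates gives $w(\xi)=\int_{S^{d-1}}U_w(v,v\cdot\xi)\,dv$.
    The function $U_w(v,\cdot)$ is continuous, even in $\tau$, and harmonic off the real axis.
    In the upper half-plane, $\partial_\tau U_w$ is the Poisson integral of $-\pi m_w(v,\cdot)$, so the distributional Laplacian of $U_w(v,\cdot)$ is $-2\pi m_w(v,s)\delta_0(\tau)$.
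    Consequently, if $|m_w|\leq\Lambda$, then $|\partial_\tau U_w|\leq\pi\Lambda$ and $U_w(v,s+i\tau)+\pi\Lambda|\tau|$ is subharmonic.
    In this case
    \begin{equation*}
        u_w(\zeta)=\int_{S^{d-1}}\bigl(U_w(v,v\cdot\zeta)+\pi\Lambda|v\cdot\operatorname{Im}\zeta|\bigr)\,dv
    \end{equation*}
    is plurisubharmonic, and $|u_w(\xi+i\eta)-w(\xi)|\leq C_d\Lambda|\eta|$.

    Let $\omega_K$ be the $K$th partial sum of $\omega$.
    It suffices to find $\Lambda$ with $|m_{\omega_K}|\leq\Lambda$ for all $K$.
    Indeed, the functions $u_{\omega_K}$ are then locally uniformly bounded, and the upper semicontinuous regularization of $\limsup_Ku_{\omega_K}$ is plurisubharmonic and satisfies \eqref{e:psh}.

    We first claim that $I_w\equiv0$ implies $m_w(v,0)=0$ for all $v$.
    The odd part of $w$ contributes to neither quantity, so we may assume that $w$ is even.
    Then $\int_0^\infty w(sv)s^{-2}\,ds=0$ for every $v$, and hence
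    \begin{equation*}
        W(rv)=r\int_0^rw(sv)s^{-2}\,ds\qquad(r>0)
    \end{equation*}
    defines a function $W\in C_c^\infty(\R^d\setminus\{0\})$ with $w=\xi\cdot\nabla W-W$.
    Taking Fourier transforms gives $\widehat w(rv)|r|^d=-\partial_r\bigl(r|r|^d\,\widehat W(rv)\bigr)$, and the claim follows by integration.

    Fix a real radial $\phi\in C_c^\infty(\R^d\setminus\{0\})$ with $I_\phi\equiv1$.
    By the claim, $m_{w_k}(v,0)=c_km_\phi(v,0)$.
    Since the $\widehat w_k$ are bounded in the Schwartz class, we also have
    \begin{equation*}
        |m_{w_k}(v,s)-m_{w_k}(v,0)|\leq C|s|\qquad\text{and}\qquad|m_{w_k}(v,s)|\leq C|s|^{-1},
    \end{equation*}
    the second bound by one integration by parts.
    A change of variables now yields
    \begin{equation*}
        m_{\omega_K}(v,s)=\sum_{k\leq K}m_{w_k}(v,2^{-k}s)=m_\phi(v,0)\sum_{k\leq K,\ 2^k\geq|s|}c_k+O(1),
    \end{equation*}
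    which is bounded uniformly in $K$, $v$ and $s$.
\end{proof}

\subsection{Constructing the multiplier}
\begin{proof}[Proof of Proposition~\ref{p:unique}]
    Suppose that $g\neq0$.
    Convolve $g$ with a smooth function of small support, and then multiply by a Schwartz function whose Fourier transform is supported in $B(0,1)$.
    For suitable choices, the result is a non-zero Schwartz function which vanishes on a ball, and its spectrum lies within distance $1$ of $\supp\widehat g$.
    After a translation and a modulation, we may therefore assume that $g$ is a Schwartz function, that $g=0$ on $B(0,4\sigma)$ for some $\sigma>0$, and that $\widehat g(0)\neq0$.
    The new spectrum $\Gamma=\supp\widehat g$ lies within bounded distance of the old one.
    Halving $\nu$ and discarding finitely many elements of $S$, we may assume that $\Gamma$ is $\nu$-line porous at $(0,2^k)$ for every $k\in S$.

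    We begin by constructing a weight.
    For $k\in S$, let
    \begin{equation*}
        Z_k=\{z:|z|\leq1,\ \dist(z,2^{-k}\Gamma)\geq\nu\},\qquad\chi_k=\rho_{Z_k,\nu/6}.
    \end{equation*}
    Then $\chi_k$ vanishes on $2^{-k}\Gamma$, and since $0\in\Gamma$ it is supported in $\{\nu/2\leq|\xi|\leq2\}$.
    Every line through the origin meets $Z_k$, so $I_{\chi_k}\geq\nu/12$.
    The functions
    \begin{equation*}
        \psi_k(\xi)=\chi_k(\xi)/I_{\chi_k}(\xi/|\xi|)
    \end{equation*}
    are therefore uniformly bounded in each $C^m$.
    As $I_{\chi_k}$ is even, $I_{\psi_k}\equiv1$.

    Enumerate $S$ as $k_0<k_1<\cdots$.
    Since $S$ has positive lower density, the ratios $k_l/k_{l-1}$ are bounded, and hence so are the numbers $\gamma_l=\sum_{k_{l-1}<k\leq k_l}1/k$.
    Fix a radial function $\phi\geq0$ in $C_c^\infty(\R^d\setminus\{0\})$ which is positive on $\{1\leq|\xi|\leq2\}$ and has $I_\phi\equiv1$.
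    Set $w_k=0$ for $k\leq k_0$, and for $k>k_0$ set
    \begin{equation*}
        w_k=\begin{cases}-\phi/k+\gamma_l\psi_k&\text{if }k=k_l,\\-\phi/k&\text{if }k\notin S.\end{cases}
    \end{equation*}
    The partial sums of the constants $I_{w_k}$ lie in $[-\sup_l\gamma_l,0]$, so Lemma~\ref{l:psh} provides $\omega$ and $u$.
    The terms involving $\psi_k$ vanish on $\Gamma$, and so
    \begin{equation}\label{e:decay}
        \omega(\xi)\leq-c|\xi|/\log|\xi|\qquad\text{for all }\xi\in\Gamma\text{ with $|\xi|$ large}.
    \end{equation}

    Next, apply (H) to $2\epsilon u$, where $\epsilon>0$ is small.
    By the mean value inequality on unit balls, \eqref{e:psh}, and the Lipschitz property of $\omega$, the resulting function $F$ satisfies
    \begin{equation}\label{e:F}
        |F(\zeta)|\leq C_\epsilon(1+|\zeta|)^{3d}e^{\epsilon\omega(\xi)+C\epsilon|\eta|},\qquad\zeta=\xi+i\eta.
    \end{equation}
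    Since $|\omega(\xi)|\leq C|\xi|$, we can fix $\epsilon$ so small that $|F(\zeta)|\leq Ce^{\tau|\zeta|}$, where $\tau=\sigma/(e\sqrt d)$.
    Cauchy's estimates then show that the Taylor coefficients of $F=\sum_\alpha F_\alpha\zeta^\alpha$ obey $|F_\alpha|\leq C(e\tau)^{|\alpha|}/\alpha!$.

    Define $G$ by $\widehat G=F\widehat g$.
    Then $G\neq0$, because $F(0)\widehat g(0)\neq0$.
    By \eqref{e:decay} and \eqref{e:F}, the function $|\widehat G(\xi)|\exp(c'|\xi|/\log(e+|\xi|))$ is integrable for some $c'>0$.
    Thus for $m\geq2$, the $m$th derivative of $G$ along any line is bounded by
    \begin{equation*}
        C\sup_{r\geq0}\,(2\pi r)^me^{-c'r/\log(e+r)}\leq(C'm\log m)^m.
    \end{equation*}
    By (DC), applied on lines through the origin, we reach a contradiction once we show that $G=0$ on $B(0,\sigma)$.

    For $t>0$, define $g_t$ and $G_t$ by multiplying $\widehat g$ and $\widehat G$ by $e^{-\pi t|\xi|^2}$.
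    The function
    \begin{equation*}
        g_t(z)=t^{-d/2}\int_{|x|\geq4\sigma}g(x)e^{-\pi(z-x)\cdot(z-x)/t}\,dx
    \end{equation*}
    is entire.
    On $\{|\operatorname{Re}z|\leq2\sigma,\ |\operatorname{Im}z|\leq\sigma\}$, it is bounded by $\delta_t=t^{-d/2}e^{-3\pi\sigma^2/t}\|g\|_1$.
    Hence $|\partial^\alpha g_t(x)|\leq\alpha!\,(\sqrt d/\sigma)^{|\alpha|}\delta_t$ for $x\in B(0,\sigma)$.
    The Gaussian factor allows us to integrate the Taylor series of $F$ term by term, so for such $x$,
    \begin{equation*}
        |G_t(x)|=\Bigl|\sum_\alpha F_\alpha(2\pi i)^{-|\alpha|}\partial^\alpha g_t(x)\Bigr|\leq C\delta_t\sum_\alpha(2\pi)^{-|\alpha|}.
    \end{equation*}
    As $t\to0$, we have $\delta_t\to0$ and $G_t(x)\to G(x)$.
    Thus $G(x)=0$.
\end{proof}

\section{Uncertainty from a positive proportion of scales}\label{s:main}

We now prove Theorem~\ref{it:main}.
With $\Sigma=h^{-1}Y$, the norm in \eqref{e:fup} equals $\|\one_X\one_\Sigma(D)\|$, and we work with this operator.

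\subsection{An inequality at a single scale}
The first step converts Proposition~\ref{p:unique} into an estimate.
Compactness was used for a related purpose by Jaye and Mitkovski \cite{JM}.
Here it is applied around each point of phase space separately.

\begin{proposition}\label{p:single}
    Let $\nu,\varepsilon\in(0,1)$.
    There are $M\in\N$ and $L\geq1$, depending only on $d,\nu,\varepsilon$, with the following property.
    Given $X,\Sigma\subset\R^d$, let $X_0$ be the set of $x\in X$ such that $X$ is $\nu$-porous at $(x,1)$, and let $\Sigma_0$ be the set of $\xi\in\Sigma$ such that
    \begin{equation}\label{e:good}
        \#\{0\leq k<m:\Sigma\text{ is $\nu$-line porous at }(\xi,2^k)\}\geq\varepsilon m\qquad\text{for }m=1,\ldots,M.
    \end{equation}
    Then there are real functions $a,b$ with $\|a\|_{C^{d+2}},\|b\|_{C^{d+2}}\leq L$ such that
    \begin{equation*}
        a\geq\one_{X_0}\text{ on }X,\qquad b\geq\one_{\Sigma_0}\text{ on }\Sigma,\qquad a+b(D)\leq1+\varepsilon.
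    \end{equation*}
\end{proposition}

\begin{proof}
    Let $0<\delta<1$ be a constant to be chosen in terms of $d$ and $\varepsilon$, and put
    \begin{equation*}
        a_0=\rho_{X_0,1/\delta},\qquad b_0=\rho_{\Sigma_0,1/\delta},\qquad s=1-\rho_{X,\nu/6},\qquad t=1-\rho_{\Sigma,1}.
    \end{equation*}
    For $z=(x,\xi)\in\R^{2d}$, write $\pi_zg(u)=e^{-2\pi i\xi\cdot u}g(u+x)$.
    Let $\varphi(u)=2^{d/4}e^{-\pi|u|^2}$ and $\lambda(u)=(1+|u|^2)^{-d/2}$, and set $\|g\|_*=\|\lambda\cdot\widehat{\lambda g}\|_2$.
    The tempered distributions with $\|g\|_*<\infty$ form a Hilbert space, on which pairing with any Schwartz function is continuous.
    By the theorems of Plancherel and Fubini,
    \begin{equation}\label{e:planch}
        \int_{\R^{2d}}|\langle\pi_zg,\varphi\rangle|^2\,dz=\|g\|_2^2,\qquad\int_{\R^{2d}}\|\pi_zg\|_*^2\,dz=\|\lambda\|_2^4\,\|g\|_2^2.
    \end{equation}

    We claim that there is an $M=M(d,\nu,\varepsilon,\delta)$ such that
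    \begin{equation}\label{e:local}
        |\langle\pi_zg,\varphi\rangle|^2\leq\delta\|\pi_zg\|_*^2+M\|\pi_z(sg)\|_*^2+M\|\pi_z(t(D)g)\|_*^2
    \end{equation}
    for all $X,\Sigma$, all $g\in L^2$, and all $z=(x,\xi)$ with $a_0(x)b_0(\xi)>0$.

    If not, then for each $M$ there is a counterexample, with sets $X^M,\Sigma^M$ and functions $s_M,t_M,g_M$.
    Translating the sets, we may assume that $z=0$, and we normalize so that $\|g_M\|_*=1$.
    Since $\langle g_M,\varphi\rangle$ is bounded, we have
    \begin{equation}\label{e:tozero}
        \|s_Mg_M\|_*\to0\qquad\text{and}\qquad\|t_M(D)g_M\|_*\to0.
    \end{equation}
    Along a subsequence, $g_M$ converges weakly to a tempered distribution $g$ with $|\langle g,\varphi\rangle|^2\geq\delta$.

    As $a_0(0)>0$, there are points $u_M$ with $|u_M|\leq4/\delta+1$ and $\dist(u_M,X^M)\geq\nu$.
    Then $s_M=1$ on $B(u_M,\nu/2)$.
    By \eqref{e:tozero}, $g$ vanishes near any accumulation point of $(u_M)$.

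    As $b_0(0)>0$, there are points $\xi_M\in\Sigma^M_0$ with $|\xi_M|\leq4/\delta$.
    Let $S_M$ be the set of integers $k\geq0$ such that $\Sigma^M$ is $\nu$-line porous at $(\xi_M,2^k)$.
    Along a further subsequence, $\xi_M\to\xi_\infty$ and $\one_{S_M}\to\one_S$ pointwise.
    By \eqref{e:good}, $S$ has lower density at least $\varepsilon$.
    Fix a large $k\in S$ and a direction $v$.
    For all large $M$ in the subsequence, there is an $r_M\in[-2^k,2^k]$ such that $t_M=1$ on $B(\xi_M+r_Mv,\nu2^k-3)$.
    By \eqref{e:tozero}, $\widehat g$ vanishes on $B(\xi_\infty+rv,\nu2^k-3)$, where $r$ is an accumulation point of $(r_M)$.
    Thus $\supp\widehat g$ is $(\nu/2)$-line porous at $(\xi_\infty,2^k)$ for all large $k\in S$.
    Proposition~\ref{p:unique} gives $g=0$, and this contradiction proves \eqref{e:local}.

    Now fix $g\in L^2$, and let $\mu$ be the measure $|\langle\pi_zg,\varphi\rangle|^2\,dz$.
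    Its marginals in $x$ and $\xi$ have densities $|g|^2*\varphi^2$ and $|\widehat g|^2*\varphi^2$.
    Since $a_0$ and $b_0$ have Lipschitz constants $O_d(\delta)$ and take values in $[0,1]$,
    \begin{align*}
        \langle(a_0+b_0(D))g,g\rangle&\leq\int\bigl(a_0(x)+b_0(\xi)\bigr)\,d\mu+O_d(\delta)\|g\|_2^2\\
        &\leq(1+O_d(\delta))\|g\|_2^2+\mu\{(x,\xi):a_0(x)b_0(\xi)>0\}.
    \end{align*}
    We estimate the last term by integrating \eqref{e:local} and using \eqref{e:planch}.
    As $s^2\leq s$ and $t^2\leq t$, the result is
    \begin{equation*}
        a_0+b_0(D)\leq1+C_d\delta+C_dM\bigl(s+t(D)\bigr),
    \end{equation*}
    where $C_d\geq1$ depends only on $d$.
    Take $\delta=\varepsilon/C_d$, $a=a_0-C_dMs$, and $b=b_0-C_dMt$.
    Since $s=0$ on $X$ and $t=0$ on $\Sigma$, these functions have the stated properties.
\end{proof}

\subsection{Combining the scales}
The next lemma shows that inequalities of this type can be exponentiated at all scales at once, with an error of second order.

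\begin{lemma}\label{l:combine}
    For every $L\geq1$ there are $\kappa_0>0$ and $C_0$, depending only on $d$ and $L$, such that the following holds.
    Let $J\subset\N$ be finite and let $\Lambda\geq0$.
    For $j\in J$, let $a_j,b_j$ be real functions with $C^{d+2}$ norms at most $L$ which satisfy $a_j+b_j(D)\leq\Lambda$.
    Set
    \begin{equation*}
        \Phi(x)=\sum_{j\in J}a_j(2^jx),\qquad\Psi(\xi)=\sum_{j\in J}b_j(2^{-j}\xi).
    \end{equation*}
    Then for $0<\kappa\leq\kappa_0$,
    \begin{equation*}
        \bigl\|e^{\kappa\Phi}e^{\kappa\Psi(D)}\bigr\|\leq\exp\bigl((\kappa\Lambda+C_0\kappa^2)\,\#J\bigr).
    \end{equation*}
\end{lemma}

\begin{proof}
    Implicit constants in this proof depend only on $d$ and $L$.
    We use induction on $\#J$, the case $J=\varnothing$ being trivial.
    Let $j=\max J$, and let $\Phi',\Psi'$ be the sums over $J\setminus\{j\}$.
    Then
    \begin{equation*}
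        e^{\kappa\Phi}e^{\kappa\Psi(D)}=\Bigl(e^{\kappa a_j(2^j\cdot)}\,e^{\kappa\Phi'}e^{\kappa b_j(2^{-j}D)}e^{-\kappa\Phi'}\Bigr)\,e^{\kappa\Phi'}e^{\kappa\Psi'(D)}.
    \end{equation*}
    After conjugation by a unitary dilation, the operator in parentheses becomes
    \begin{equation}\label{e:step}
        e^{\kappa a_j}\exp\bigl(\kappa\,Wb_j(D)W^{-1}\bigr),\qquad\text{where }W(x)=e^{\kappa\Phi'(2^{-j}x)}.
    \end{equation}
    We will show that, in operator norm,
    \begin{equation}\label{e:conj}
        Wb_j(D)W^{-1}=b_j(D)+O(\kappa).
    \end{equation}
    Given this, the operator \eqref{e:step} equals $1+\kappa(a_j+b_j(D))+O(\kappa^2)$.
    For small $\kappa$ we have $0\leq1+\kappa(a_j+b_j(D))\leq1+\kappa\Lambda$.
    So \eqref{e:step} has norm at most $\exp(\kappa\Lambda+C_0\kappa^2)$, which closes the induction.

    To prove \eqref{e:conj}, note first that
    \begin{equation*}
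        |\log W(x)-\log W(x')|\lesssim\kappa\sum_{l\geq1}\min\{1,2^{-l}|x-x'|\}\lesssim\kappa\log(2+|x-x'|).
    \end{equation*}
    If $\kappa_0$ is small enough, it follows that
    \begin{equation}\label{e:slow}
        |W(x)/W(x')-1|\lesssim\kappa(1+|x-x'|).
    \end{equation}
    Next, let $\Delta_k=k+[0,1)^d$ for $k\in\Z^d$.
    We have
    \begin{equation}\label{e:offdiag}
        \|\one_{\Delta_k}b_j(D)\one_{\Delta_l}\|\lesssim(1+|k-l|)^{-d-2}.
    \end{equation}
    Indeed, we may assume that $R=\dist(\Delta_k,\Delta_l)\geq1$.
    Fix $\chi\in C_c^\infty(B(0,1))$ equal to $1$ near $0$, and let $\tilde b$ be the convolution of $b_j$ with $R^d\widehat\chi(R\,\cdot)$.
    The convolution kernel of $\tilde b(D)$ is supported in $B(0,R)$, so $\one_{\Delta_k}\tilde b(D)\one_{\Delta_l}=0$.
    Since $\widehat\chi$ has integral $1$ and all of its higher moments vanish, Taylor's theorem gives $\|b_j-\tilde b\|_\infty\lesssim R^{-d-2}$.
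    This proves \eqref{e:offdiag}.

    Finally, let $W_0=\sum_kW(k)\one_{\Delta_k}$.
    By \eqref{e:slow} and \eqref{e:offdiag}, the $(k,l)$ block of $W_0b_j(D)W_0^{-1}-b_j(D)$ has norm $O(\kappa(1+|k-l|)^{-d-1})$.
    Schur's test shows that this operator has norm $O(\kappa)$.
    By \eqref{e:slow}, both $W/W_0$ and $W_0/W$ are $1+O(\kappa)$ uniformly, and \eqref{e:conj} follows.
\end{proof}

\subsection{Selecting good scales}
To apply Proposition~\ref{p:single}, we need scales from which the holes have positive frequency on every initial window.
We find them by the pigeonholing which underlies Pliss's lemma \cite{Pl} and Furstenberg's construction of microsets \cite{Fu}.

\begin{lemma}\label{l:select}
    Let $Q\subset[n]$, $M\in\N$, and $\varepsilon\in(0,1)$.
    All but at most $\varepsilon(n+M)$ elements $j\in Q$ satisfy
    \begin{equation*}
        \#\bigl(Q\cap[j,j+m)\bigr)\geq\varepsilon m\qquad\text{for }m=1,\ldots,M.
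    \end{equation*}
\end{lemma}

\begin{proof}
    Take the least exceptional $j\in Q$, together with an interval $[j,j+m)$ on which the inequality fails.
    Repeat with the least exceptional element which is at least $j+m$, and so on.
    The resulting intervals are disjoint, lie in $[1,n+M)$, and cover all exceptional elements.
    Together they contain at most $\varepsilon(n+M)$ elements of $Q$.
\end{proof}

We can now prove the estimate under a counting hypothesis.
The case $J=[n]$ already gives the positive part of Corollary~\ref{ic:mean}.

\begin{proposition}\label{p:count}
    Let $\nu,\theta\in(0,1)$.
    There are $\gamma=\gamma(d,\nu,\theta)>0$ and $C=C(d,\nu,\theta)$ with the following property.
    If $J\subset[n]$ and $X,Y\subset\R^d$ are Borel sets such that
    \begin{equation*}
        \#\bigl(J\cap P_\nu(X,x)\bigr)+\#\bigl(J\cap Q_\nu(Y,y)\bigr)\geq\#J+\theta n\qquad\text{for all }x\in X\text{ and }y\in Y,
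    \end{equation*}
    then $\|\one_Y\F_h\one_X\|\leq Ch^\gamma$.
\end{proposition}

\begin{proof}
    We may assume that $X$ and $Y$ are non-empty.
    Let $n_X$ and $n_Y$ be the minima of the two terms on the left, so that $n_X+n_Y\geq\#J+\theta n$.
    Set $\varepsilon=\theta/4$ and $\Sigma=h^{-1}Y$, and take $M,L$ from Proposition~\ref{p:single}.
    For $j\in J$, let $a_j,b_j$ be the functions which that proposition assigns to the sets $2^jX$ and $2^{-j}\Sigma$.
    Define $\Phi$ and $\Psi$ as in Lemma~\ref{l:combine}.

    For $x\in X$, each term $a_j(2^jx)$ is non-negative, and it is at least $1$ if $j\in P_\nu(X,x)$.
    For $y\in Y$, each term $b_j(2^{-j}y/h)$ is non-negative, and it is at least $1$ if $j$ is a non-exceptional element of $Q_\nu(Y,y)$ in the sense of Lemma~\ref{l:select}.
    Hence
    \begin{equation*}
        \Phi\geq n_X\text{ on }X\qquad\text{and}\qquad\Psi\geq n_Y-\varepsilon(n+M)\text{ on }\Sigma.
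    \end{equation*}
    By Lemma~\ref{l:combine} with $\Lambda=1+\varepsilon$,
    \begin{align*}
        \|\one_X\one_\Sigma(D)\|&\leq\|\one_Xe^{-\kappa\Phi}\|_\infty\,\bigl\|e^{\kappa\Phi}e^{\kappa\Psi(D)}\bigr\|\,\|\one_\Sigma e^{-\kappa\Psi}\|_\infty\\
        &\leq\exp\bigl(-\kappa(\theta-2\varepsilon-C_0\kappa)n+\kappa\varepsilon M\bigr).
    \end{align*}
    The choice $\kappa=\min\{\kappa_0,\theta/(4C_0)\}$ gives the result with $\gamma=\kappa\theta/4$.
\end{proof}

\subsection{Sorting the points}
It remains to split $X$ and $Y$ into pieces for which a single set $J$ works.
We keep the number of pieces small by recording the porous scales only at a very coarse resolution.

For $R\in\N$, an \emph{$R$-block} is a non-empty set of the form $((l-1)R,lR]\cap[n]$ with $l\in\N$.
There are at most $n/R+1$ of these.
For $A\subset[n]$, let $A^R$ be the union of the $R$-blocks which meet $A$.

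A set which is $\nu$-porous at $(x,r)$ is $(\nu/t)$-porous at $(x,tr)$ for every $t\geq1$, and the same holds for line porosity.
Therefore
\begin{equation}\label{e:shift}
    \begin{aligned}
        \bigl(P_\nu(X,x)^R-R\bigr)\cap[n]&\subset P_{4^{-R}\nu}(X,x),\\
        \bigl(Q_\nu(Y,y)^R+R\bigr)\cap[n]&\subset Q_{4^{-R}\nu}(Y,y).
    \end{aligned}
\end{equation}
Also, for fixed $\nu$ and $r$, both porosity conditions are closed conditions on the base point.
All the pieces constructed below are thus Borel.

\begin{proof}[Proof of Theorem~\ref{it:main}]
    Let $\varepsilon=\theta/20$ and $K=\lceil2/\varepsilon\rceil$.
    Set $R_1=T+1$.
    Given $R_i$, let $\gamma_i=\gamma(d,4^{-R_i}\nu,\theta/2)$ be as in Proposition~\ref{p:count}, and choose a multiple $R_{i+1}$ of $R_i$ such that
    \begin{equation*}
        R_i/R_{i+1}\leq\varepsilon\qquad\text{and}\qquad2/R_{i+1}\leq\gamma_i/2.
    \end{equation*}
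    Since the norm in \eqref{e:fup} is at most $1$, we may assume that $\varepsilon n\geq R_K$.

    Call $i\in[K]$ \emph{stable} for $A\subset[n]$ if $\#(A^{R_{i+1}}\setminus A^{R_i})\leq\varepsilon n$.
    The sets $A^{R_i}$ increase with $i$, so fewer than $1/\varepsilon$ indices are unstable.
    In particular, any two subsets of $[n]$ have a common stable index.
    Partition $X$ into at most $2^K$ parts according to the set of stable indices of $P_\nu(X,x)$, and partition $Y$ in the same way using $Q_\nu(Y,y)$.

    Fix a part $X'$ of $X$, a part $Y'$ of $Y$, and an index $i$ which is stable for both.
    Write $R=R_i$, $R'=R_{i+1}$ and $\nu'=4^{-R}\nu$, and observe that $R(n/R'+1)\leq2\varepsilon n$.
    Partition $X'$ further according to the set $P_\nu(X,x)^{R'}$, and $Y'$ according to $Q_\nu(Y,y)^{R'}$.
    Each partition has at most $2^{n/R'+1}$ pieces.
    For a pair of pieces $X''$ and $Y''$, the set
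    \begin{equation*}
        J=P_\nu(X,x)^{R'}\cap Q_\nu(Y,y)^{R'}
    \end{equation*}
    does not depend on the choice of $x\in X''$ and $y\in Y''$.

    Since $T\leq R$, every index counted by $N_T(P_\nu(X,x),Q_\nu(Y,y))$ lies in $J$, unless it is among the first or last $R$ elements of its $R'$-block.
    Hence $\#J\geq\theta n-4\varepsilon n$.

    All but at most $2\varepsilon n$ elements $j\in J$ satisfy $j+R\in J$.
    By stability, all but at most $\varepsilon n$ of these satisfy $j+R\in P_\nu(X,x)^R$.
    So \eqref{e:shift} gives $\#(J\setminus P_{\nu'}(X,x))\leq3\varepsilon n$.
    The same argument with $j-R$ gives $\#(J\setminus Q_{\nu'}(Y,y))\leq3\varepsilon n$.
    Porosity is inherited by subsets, and we conclude that
    \begin{equation*}
        \#\bigl(J\cap P_{\nu'}(X'',x)\bigr)+\#\bigl(J\cap Q_{\nu'}(Y'',y)\bigr)\geq2\,\#J-6\varepsilon n\geq\#J+\theta n/2.
    \end{equation*}
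    Applying Proposition~\ref{p:count} and summing over the pairs $(X'',Y'')$,
    \begin{equation*}
        \|\one_{Y'}\F_h\one_{X'}\|\leq4\cdot2^{2n/R'}\cdot Ch^{\gamma_i}\leq4Ch^{\gamma_i/2}.
    \end{equation*}
    There are at most $4^K$ pairs $(X',Y')$, so \eqref{e:fup} holds with $\beta=\min_{i\leq K}\gamma_i/2$.
\end{proof}

\section{Sharpness and an application}\label{s:sharp}

In this section, we prove Theorem~\ref{it:char} and Corollary~\ref{ic:mean}, and then apply the latter to fractal percolation.

\subsection{Sets with complementary porous scales}
Our examples are multiscale versions of the Dirac combs which are extremal for the discrete uncertainty principle \cite{DS}.

\begin{lemma}\label{l:example}
    Let $P,Q\subset[n]$ and $T\in\N$.
    There are compact sets $X,Y\subset[0,1]^d$ such that $P\subset P_{1/2}(X,x)$ for all $x\in X$, $Q\subset Q_{1/2}(Y,y)$ for all $y\in Y$, and
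    \begin{equation*}
        \log_2\|\one_Y\F_h\one_X\|\geq-C_d\Bigl(\frac nT+1+T\,N_T(P,Q)\Bigr).
    \end{equation*}
\end{lemma}

\begin{proof}
    Let $w\geq2$ be the least integer with $2^w\geq4\sqrt d$.
    The \emph{core} of a $T$-block is what remains after deleting its first $w$ and last $w$ elements.
    Let $I$ be the union of the cores of the blocks disjoint from $P$.
    Let $J$ be the union of the cores of the blocks which meet $P$ but not $Q$.
    At most $N_T(P,Q)$ blocks meet both $P$ and $Q$, so
    \begin{equation}\label{e:missing}
        n-\#I-\#J\leq2w(n/T+1)+T\,N_T(P,Q).
    \end{equation}
    Define
    \begin{align*}
        X_1&=\Bigl\{\sum_{i\in I}e_i2^{-i}:e_i\in\{0,1\}\Bigr\}+[0,2^{-n-w}],\\
        \Sigma_1&=\Bigl\{\sum_{j\in J}e_j2^{j}:e_j\in\{0,1\}\Bigr\}+[0,2^{-w}],
    \end{align*}
    and put $X=X_1^d$ and $Y=h\Sigma_1^d$.
    Both sets lie in $[0,1]^d$.

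    We first check the porosity.
    If $k\in P$, then $I\cap[k-w,k+w]=\varnothing$.
    With $r=2^{-k}$, this gives
    \begin{equation*}
        X_1\subset2^{w+1}r\Z+[0,2^{1-w}r].
    \end{equation*}
    Thus any two points of $X$ are at distance at most $r/2$ or at least $2r$.
    So if $x\in X$ and $|z-x|=r$, then $\dist(z,X)\geq r/2$.
    If $k\in Q$, the same inclusion holds for $\Sigma_1$ with $r=2^k$, and hence $Y$ is $(1/2)$-line porous at $(y,2^kh)$ for all $y\in Y$.

    For the lower bound, define $f\in L^2(\R)$ by $\widehat f=\one_{\Sigma_1}$.
    Then $\|f\|_2^2=2^{\#J-w}$, and
    \begin{equation*}
        |f(x)|\geq2^{\#J-w-1}\prod_{j\in J}|\cos(\pi2^jx)|\qquad\text{for }x\in[0,1].
    \end{equation*}
    Let $x\in X_1$, and let $j\in J$ lie in a core with largest element $j^*$.
    Then $j^*\leq n-w$, and every $i\in I$ with $i>j$ exceeds $j^*+2w$.
    Therefore $\dist(2^jx,\Z)\leq2^{j-j^*}/8$.
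    So each core contributes a factor of at least $\prod_{l\geq0}\cos(2^{-l}\pi/8)\geq1/2$ to the product.
    Since $X_1$ has measure $2^{\#I-n-w}$, we obtain
    \begin{equation*}
        \frac{\|\one_{X_1}f\|_2^2}{\|f\|_2^2}\geq2^{-2w-2}\cdot2^{-2(n/T+1)}\cdot2^{-(n-\#I-\#J)}.
    \end{equation*}
    The lemma follows from \eqref{e:missing} by testing $\one_X\one_{\Sigma_1^d}(D)$ on $f\otimes\cdots\otimes f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{it:char}]
    Since $N_T(P,Q)$ is monotone in $P$ and $Q$, Theorem~\ref{it:main} shows that (iii) implies (i); finitely many values of $n$ are absorbed into $C$.
    Clearly (i) implies (ii).

    Suppose that (ii) holds with exponent $\beta$ and that (iii) fails.
    For each $T\in\N$, there are then $P\in\mathcal P_n$ and $Q\in\mathcal Q_n$ with $N_T(P,Q)=o(n)$ along a sequence $n\to\infty$.
    The pairs given by Lemma~\ref{l:example} are $(1/2,n)$-admissible, so $\beta\leq C_d/T$.
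    As $T$ is arbitrary, this contradicts $\beta>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{ic:mean}]
    If $p+q>1$, apply Theorem~\ref{it:main} with $T=0$ and $\theta=(p+q-1)/2$.
    If $p+q\leq1$, let $P$ consist of the first $\lceil pn\rceil$ elements of $[n]$, and let $Q$ consist of the last $\lceil qn\rceil$.
    Then $N_T(P,Q)\leq T+1$ for every $T$.
    So condition (ii) of Theorem~\ref{it:char} fails for $\mathcal P_n=\{P\}$ and $\mathcal Q_n=\{Q\}$.
\end{proof}

\subsection{Fractal percolation}\label{ss:perc}
Fix $0<\varrho<1$.
Retain each closed dyadic cube of generation at least $1$ in $\R^d$ with probability $\varrho$, independently of all the others.
The fractal percolation set $K$ consists of the points which lie in a nested sequence of retained subcubes of $[0,1]^d$, one from each generation.
When $K$ is non-empty, it almost surely contains cubes in which all descendants are retained for arbitrarily many generations and meet $K$.
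Proposition~\ref{p:known} therefore does not apply to it.

\begin{proposition}
    Let $K$ and $K'$ be fractal percolation sets in $\R^d$ with parameters $\varrho,\varrho'\in(0,1)$ and with any joint distribution.
    There is a $\beta=\beta(d,\varrho,\varrho')>0$ such that, almost surely, $\|\one_{K'(h)}\F_h\one_{K(h)}\|=O(h^\beta)$ as $n\to\infty$.
\end{proposition}

\begin{proof}
    Mean porosity of $K$ is studied in \cite{BJ,CORS}.
    We need a version with lines which is uniform over all points, so we give the argument.

    Let $m$ be large, let $\Delta$ be a dyadic cube of side length $r=2^{-j}$, and put $r'=2^{-m}r$.
    Choose $O_d(4^{dm})$ segments of length $r$ such that every segment of length $r$ starting in $\Delta$ is within Hausdorff distance $r'/2$ of one of them.
    On each chosen segment, mark at least $c_d2^m$ points $z$ so that the balls $B(z,r')$ meet pairwise disjoint families of cubes of generation $j+m$.
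    Each family has at most $4^d$ members.
    Call $\Delta$ \emph{good} if each chosen segment has a family containing no retained cube, and \emph{bad} otherwise.

    If $\Delta$ is good, then $K$ is $2^{-m-1}$-line porous at $(x,r)$ for every $x\in\Delta$.
    The probability that $\Delta$ is bad is at most
    \begin{equation*}
        \varepsilon_m=C_d4^{dm}\bigl(1-(1-\varrho)^{4^d}\bigr)^{c_d2^m},
    \end{equation*}
    and these events are independent for cubes of distinct generations.
    Fix $m$ with $2^{d+1}\varepsilon_m^{1/5}<1$.
    For a given cube of generation $n$, the probability that more than $n/5$ of the cubes of generations $1,\ldots,n$ containing it are bad is at most $2^n\varepsilon_m^{n/5}$.
    By the Borel--Cantelli lemma, almost surely for all large $n$ this happens for none of the $3^d2^{dn}$ cubes of generation $n$ in $[-1,2]^d$.

    For $j\leq n-m-2$, passing from $K$ to $K(h)$ at most halves the porosity constant at scale $2^{-j}$.
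    Thus for all large $n$ and all $x\in K(h)$, both $P_\nu(K(h),x)$ and $Q_\nu(K(h),x)$ have at least $3n/4$ elements, where $\nu=2^{-m-2}$.
    The same argument applies to $K'$.
    Corollary~\ref{ic:mean}, with $p=q=3/4$ and the smaller of the two values of $\nu$, completes the proof.
\end{proof}

\end{document}
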